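\documentclass[11pt]{article}

\usepackage{hyperref}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\termdef}[1]{\textbf{#1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\gram}{\mathcal{G}}
\newcommand{\fam}{\mathcal{S}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cut}{\mathbf{cut}}
\newcommand{\flux}{\mathbf{flux}}
\newcommand{\pair}{\mathrm{Pair}}
\newcommand{\code}[1]{\langle #1\rangle}
\newcommand{\rev}{\mathsf{R}}
\newcommand{\skp}{{\diamond}}

\begin{document}

\title{Synchronous Context-Free Grammars \\ and Unconditional Lower Bounds for Parsing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The cost of parsing with a Synchronous Context-Free Grammar (SCFG) is
usually measured by its best tabular strategy. We compare this measure
with the size of the best arithmetic circuit for inside weights, under no
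complexity assumption and no restriction on the circuit. We exhibit one
context-free grammar that requires size $n^{2-o(1)}$ and one binary SCFG
that requires size $n^{4-o(1)}$, the sizes of their charts. We show that a
family of rule permutations admits a uniform polynomial bound if and only
if it admits a tabular one. For an explicit family of permutations with
unbounded exponents, a linear strategy is optimal among all circuits, up to
an additive constant in the exponent. For other permutations, every tabular
strategy has an exponent that is too large by an unbounded factor. The
lower bounds hold over every finite prime field and over the integers.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A Synchronous Context-Free Grammar (SCFG) derives two strings at once, and
each of its rules may order its nonterminals differently in the two strings
\cite{AU72}. Parsers for these grammars fill a chart that has an entry for
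every pair of substrings. A long rule is processed according to a
\termdef{strategy}, which prescribes the order in which its nonterminals
are combined. The strategy determines the exponent of the running time.

Crescenzi, Gildea, Marino, Rossi and Satta \cite{CGMRS} proved that finding
the best linear strategy is NP-hard. The search for good strategies rests
on a more basic question. Does the exponent of a strategy reflect the
difficulty of parsing, or only the limitations of one family of algorithms?
An algorithm is free to ignore the rules, to build no chart, and to use
subtraction, as Valiant's parser \cite{Val75} does. Even for ordinary
Context-Free Grammars (CFGs), the known evidence against nearly linear time
has depended on conjectures or on restricted models of computation.

We study this question for the computation of \termdef{inside weights}. The
input gives a score to each symbol at each position, and the output is the
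total weight of all derivations. This is the basic operation in training a
statistical grammar. We allow any \termdef{arithmetic circuit}, that is,
any sequence of additions, subtractions and multiplications, designed
separately for each grammar and each input length $n$.

Our first result is that no circuit is polynomially smaller than the chart.
There is a fixed CFG that needs $n^{2-o(1)}$ operations, and a fixed binary
SCFG that needs $n^{4-o(1)}$, although the input has only $O(n)$ scores and
the output is a single number (Theorem~\ref{thm:binary}). The exponent of
weighted context-free parsing therefore lies between $2$ and the matrix
multiplication exponent $\omega$.

We then turn to long rules. For every $W$ we give a permutation that a
linear strategy parses with exponent $W+6$, and for which no circuit
achieves an exponent below $W-1$ (Theorem~\ref{thm:snake}). For an
arbitrary permutation whose best strategy has exponent $t$, circuits need
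exponent at least $\sqrt t/7$. Thus strategies identify exactly the families
of permutations that have uniformly polynomial parsers
(Theorem~\ref{thm:general}). They do not always find the right exponent,
however. Rules with $r$ nonterminals can always be parsed with exponent
$O(r/\sqrt{\log r})$, while the best strategy may have exponent $\Omega(r)$
(Theorem~\ref{thm:upper}).

\paragraph*{Relation with previous work}
Satta and Peserico \cite{SP05} and Gildea and \v{S}tefankovi\v{c}
\cite{GS07} proved lower bounds for tabular SCFG parsers. Gildea and Satta
\cite{GS16} studied the optimization of hierarchical strategies, and Cohen
and Gildea \cite{CG16} applied fast matrix multiplication to synchronous
recognition. Satta \cite{Sat94} and Lee \cite{Lee02} reduced Boolean matrix
multiplication to parsing with grammars that grow with the input. Abboud,
Backurs and Vassilevska Williams \cite{ABV15} obtained a lower bound for a
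fixed CFG, assuming that the known clique algorithms are optimal. To our
knowledge, no bound of the form $n^{1+\Omega(1)}$ has been published for a
fixed CFG and general arithmetic circuits.

We use two recent results, both from preprints, without reproving them. The
first is the existence of Euclidean configurations in the asymptotic
spectrum of tensors \cite{Ope26a}, stated below as Theorem~\ref{thm:price}.
All of our lower bounds depend on it. Superpolynomial lower bounds for
general circuits have recently been obtained in \cite{Ope26b,Cla26a,NW26}.
The idea of placing the indices of a tensor in Euclidean space comes from
this line of work, as does the choice of one coordinate axis for each edge
of a graph; see \cite{NW26,ATG26}. Lemma~\ref{lem:flux} is a quantitative
form of that method. One axis per edge gives only the square root of a cut
size, which is too weak for binary grammars. We use correlated directions
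to avoid this loss, and a simulation by a fixed grammar that preserves the
exponent. The simulation selects records from lists and skips the others,
in the tradition of \cite{Gre73,ABV15}.

The second result is the algorithm of Gaspers \cite{Gas26} for constraint
problems over rings, which extends the refutations of the Exponential Time
Hypothesis \cite{Ope26c,Cla26b}. Theorem~\ref{thm:upper} is a direct
application of it.

\section{Preliminaries}
\label{sec:prel}

In this section we define inside weights and the two exponents that we wish
to compare. We write $[n]=\{1,\ldots,n\}$, and $u^\rev$ for the reversal of
a string $u$. Logarithms are binary. We fix a prime $p$ and work over the
field $\F_p$ unless stated otherwise.

\subsection{Synchronous Context-Free Grammars}

A \termdef{synchronous rule} has the form
\[
A\rightarrow
[\,u_0A_1u_1\cdots A_ru_r,\;\; v_0A_{\pi(1)}v_1\cdots A_{\pi(r)}v_r\,],
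\]
where the $u_i$ and $v_i$ are terminal strings, the $A_i$ are occurrences
of nonterminals, and $\pi$ is a permutation of $[r]$. The number $r$ is the
\termdef{rank} of the rule. If each $A_i$ derives a pair of strings, then
$A$ derives the pair obtained by substituting the first members in the
first component and the second members in the second component.

An SCFG is a finite set of such rules together with a start symbol. It is
\termdef{binary} if all ranks are at most two. Keeping only one component
gives the notion of a CFG. We consider grammars in which every rule of rank
less than two contains a terminal. A derivation of strings of total length
$n$ then has $O(n)$ steps.

Each rule has a weight, and the weight of a derivation is the product of
the weights of its steps. Let $\gram(w_1,w_2)$ be the total weight of the
derivations of $[w_1,w_2]$ in $\gram$. We introduce a variable $x_{k,i,a}$
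for the \termdef{score} of terminal $a$ at position $i$ of string $k$. The
\termdef{inside polynomial} for lengths $n_1,n_2$ is
\[
Z_{\gram,n_1,n_2}=\sum_{|w_1|=n_1,\;|w_2|=n_2}\gram(w_1,w_2)
\prod_{k=1}^{2}\prod_{i=1}^{n_k}x_{k,i,w_k(i)} .
\]
For a CFG there is only one string. For instance, when the terminals are
parts of speech and the scores are the lexical probabilities of the
observed words, this expression is the probability of the sentence.

\subsection{Parsing Strategies}

Following \cite{CGMRS}, the \termdef{permutation multigraph} $G_\pi$ has
vertex set $[r]$ and, for each $i\in[r-1]$, the two edges $\{i,i+1\}$ and
$\{\pi(i),\pi(i+1)\}$. Each edge stands for a boundary shared by two
nonterminals in one of the strings. For $S\subseteq[r]$, let $\cut(S)$ be
the number of edges with exactly one end in $S$.

A \termdef{tree on} a set $V$ is a rooted tree with leaf set $V$ in which
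each internal node has two children. We identify a node with the set of
leaves below it. A strategy for $\pi$ is a tree on $[r]$. It is
\termdef{linear} if every internal node has a leaf as a child.

The step that combines siblings $S$ and $S'$ enumerates a position for each
edge leaving $S$ or $S'$. It also enumerates a position for each of the
four outer boundaries of the rule that belongs to $S\cup S'$. The exponent
of a strategy is the largest number of positions enumerated in a step. We
write $t(\pi)$ for the least exponent of a strategy.

Let $w(\pi)$ be the minimum, over all trees on $[r]$, of the largest
$\cut(S)$ at a node $S$. This is the carving width of $G_\pi$. The number
of edges leaving $S$ or $S'$ is $(\cut(S)+\cut(S')+\cut(S\cup S'))/2$, and
therefore
\begin{equation}
\label{eq:tw}
w(\pi)\le t(\pi)\le \tfrac32\, w(\pi)+4 .
\end{equation}

\subsection{Circuits and the Parsing Exponent}

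An arithmetic circuit is a sequence of gates. Each gate is a variable, a
constant, or the sum or product of two earlier gates. The circuit computes
the polynomial at its last gate, and its size is the number of gates. Let
$C_\gram(n)$ be the least $s$ such that each inside polynomial of $\gram$
for lengths at most $n$ has a circuit of size at most $s$. For a
permutation $\pi$ of rank $r\ge3$, we define the \termdef{parsing exponent}
\[
e(\pi)=\sup_{\gram}\;\limsup_{n\to\infty}\frac{\log C_\gram(n)}{\log n},
\]
where $\gram$ ranges over the SCFGs in which every rule of rank greater
than two has permutation $\pi$. Tabular parsing shows that
$e(\pi)\le\max\{6,t(\pi)\}$.

All rules in our hard grammars have weight one. A circuit with integer
constants for their inside polynomials can be reduced modulo $p$, so our
lower bounds also hold over the integers.

\section{Multigraph Polynomials and Flux}
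\label{sec:flux}

In this section we set grammars aside and prove a lower bound for
polynomials associated with multigraphs. All multigraphs are without loops
or isolated vertices.

\subsection{Multigraph Polynomials}

Let $\Gamma=(V,E)$ be a multigraph and let $b\ge2$. Write $E(v)$ for the
set of edges at $v$. We introduce a variable $y_{v,a}$ for each vertex $v$
and each assignment $a\in[b]^{E(v)}$, and define
\[
T_{\Gamma,b}=\sum_{z\in[b]^E}\;\prod_{v\in V}y_{v,\,z|_{E(v)}} .
\]
In what follows $\Gamma$ is fixed and $b$ grows.

A polynomial has \termdef{type} $S\subseteq V$ if each of its monomials is
a product of exactly one variable for each vertex in $S$. For any
polynomial $g$, let $g_S$ be the sum of its terms of type $S$. A family
$\fam$ of nonempty subsets of $V$ is \termdef{unavoidable} if every tree on
$V$ has a node in $\fam$. The following is a standard decomposition of
circuits; compare \cite{NW97}.

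\begin{lemma}
\label{lem:split}
Let $\fam$ be unavoidable. If $T_{\Gamma,b}$ has a circuit of size $s$,
then $T_{\Gamma,b}=\sum_{S\in\fam}T_S$, where each $T_S$ is a sum of $s$
products of a polynomial of type $S$ and a polynomial of type
$V\setminus S$.
\end{lemma}

\begin{proof}
Let $I$ be the ideal generated by the polynomials $g_S$, for $g$ a gate and
$S\in\fam$. Call a nonempty set $U\subseteq V$ \emph{caught} if every tree
on $U$ has a node in $\fam$. We show by induction on the gate $g$ that
$g_U\in I$ for every caught $U$.

This is clear if $U\in\fam$. Otherwise $|U|\ge2$. Moreover, in every
partition of $U$ into two nonempty sets, one of the two is caught, since
otherwise we could join two trees that avoid $\fam$. If $g$ is a variable
or a constant, then $g_U=0$. If $g$ is a sum, the claim follows by
induction. If $g=g'g''$, then
$g_U=\sum_{U'\subseteq U}g'_{U'}\,g''_{U\setminus U'}$, and each summand
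has a factor in $I$ by induction.

Since $V$ is caught, $T_{\Gamma,b}=\sum_{S\in\fam}\sum_g g_S\,q_{S,g}$ for
some polynomials $q_{S,g}$. Keeping only the terms of type $V$ replaces
each $q_{S,g}$ by its part of type $V\setminus S$.
\end{proof}

\subsection{Flux and Circuit Size}

Let $P$ be a finite set of points in a Euclidean space. A \termdef{tensor
on} $P$ is an element of $\bigotimes_{x\in P}U_x$, where the $U_x$ are
finite-dimensional vector spaces over $\F_p$. In the product $T\otimes T'$
of two such tensors, the two spaces at each point are combined into their
tensor product. A \termdef{restriction} of $T$ is obtained by applying a
linear map at each point separately. For distinct $x,y\in P$, let
$\pair_b(x,y)$ be the tensor $\sum_{i=1}^b\mathbf e_i\otimes\mathbf e_i$
with its two factors at $x$ and $y$, and with one-dimensional spaces
elsewhere.

We need the existence theorem of \cite{Ope26a} only in the following
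approximate form. The function $h$ is a rescaled logarithm of a point of
Strassen's asymptotic spectrum \cite{Str88}.

\begin{theorem}[\cite{Ope26a}]
\label{thm:price}
For every finite Euclidean point set $P$ and every $\eta>0$, there are a
real function $h$ on the nonzero tensors on $P$ and a constant $\kappa$
such that
\begin{enumerate}
\item $h(T\otimes T')=h(T)+h(T')$;
\item $h(T')\le h(T)$ if $T'$ is a restriction of $T$;
\item $h(T_1+\cdots+T_k)\le\max_i h(T_i)+\kappa\log k$;
\item $(1-\eta)\|x-y\|\log b\le h(\pair_b(x,y))\le(1+\eta)\|x-y\|\log b$.
\end{enumerate}
\end{theorem}

Orient the edges of $\Gamma$, and give each edge $e$ a unit vector $f_e$ in
some Euclidean space. The \termdef{flux} of a set $S\subseteq V$ is the
vector
\[
\flux(S)=\sum_{e\text{ leaving }S}f_e-\sum_{e\text{ entering }S}f_e .
\]
For $\phi>0$, we say that $\Gamma$ \termdef{carries flux} $\phi$ if, for
some choice of the vectors, the sets $S$ with $\|\flux(S)\|\ge\phi$ form an
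unavoidable family.

\begin{lemma}
\label{lem:flux}
If $\Gamma$ carries flux $\phi$, then every circuit for $T_{\Gamma,b}$ has
size at least $b^{\phi-o(1)}$.
\end{lemma}

\begin{proof}
Let $\fam$ be the family of sets with $\|\flux(S)\|\ge\phi$, let $N=|E|$,
and fix $0<\delta<1$. Each edge $e$ has two \emph{ends}. We place its tail
end at the point $f_e$ and its head end at $-f_e$, and write $x_\alpha$ for
the position of an end $\alpha$. The positions of the ends at vertices of
$S$ sum to $\flux(S)$, and the other positions sum to $-\flux(S)$. For
$S\in\fam$ put
\[
u_S=\delta\,\flux(S)/\|\flux(S)\| .
\]
Apply Theorem~\ref{thm:price} with $\eta=\delta^2$ to the set of all points
$x_\alpha$ and $\pm u_S$. Neither $h$ nor $\kappa$ depends on $b$.

A monomial of type $V$ gives a value in $[b]$ to each end. The coefficients
of a polynomial of type $V$ therefore form a tensor with a factor $\F_p^b$
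at $x_\alpha$ for each end $\alpha$. The tensor of $T_{\Gamma,b}$ is
$\bigotimes_e\pair_b(f_e,-f_e)$, so
\begin{equation}
\label{eq:low}
h(T_{\Gamma,b})\ge(1-\eta)\,2N\log b .
\end{equation}

Suppose that $T_{\Gamma,b}$ has a circuit of size $s$. Consider a nonzero
summand $T_S=\sum_{j=1}^s g_jg'_j$ given by Lemma~\ref{lem:split}. It is a
restriction of
\[
\pair_s(u_S,-u_S)\otimes
\bigotimes_{\alpha\text{ at }S}\pair_b(x_\alpha,u_S)\otimes
\bigotimes_{\alpha\text{ not at }S}\pair_b(x_\alpha,-u_S).
\]
Indeed, a basis vector at $u_S$ specifies an index $j$ and a monomial of
type $S$, and we map it to the coefficient of that monomial in $g_j$. At
$-u_S$ we do the same with $g'_j$.

If $\|x\|=1$ and $\|u\|=\delta$, then
\[
\|x-u\|\le\tfrac12\,(1+\|x-u\|^2)=1-x\cdot u+\tfrac12\delta^2 .
\]
Hence the $2N$ pairs of dimension $b$ above have total length at most
$2N-2\delta\phi+N\delta^2$, and
\begin{equation}
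\label{eq:up}
h(T_S)\le(1+\eta)\bigl((2N-2\delta\phi+N\delta^2)\log b+2\delta\log s\bigr).
\end{equation}
We combine (\ref{eq:low}) and (\ref{eq:up}) by the third property of $h$.
Using $(1-\eta)/(1+\eta)\ge1-2\delta^2$, we obtain
\[
\log s\ge\bigl(\phi-\tfrac52N\delta\bigr)\log b-O(1),
\]
where the last term does not depend on $b$. Since $\delta$ is arbitrarily
small, the lemma follows.
\end{proof}

\subsection{A Multigraph Whose Flux Is Close to Its Cutwidth}

If the vectors $f_e$ are orthonormal, the length of the flux is the square
root of the number of edges cut. If they are all equal, an edge entering
$S$ cancels an edge leaving $S$. We combine the two choices, using
orthonormal vectors on a path and slowly turning vectors on all other
edges.

For $M\ge2$, the \termdef{helix} $H(M,L)$ has vertex set $[L]$, a
\emph{short} edge $(i,i+1)$ for each $i\in[L-1]$, and a \emph{long} edge
$(i,i+M)$ for each $i\in[L-M]$. Its degrees are at most four, and at most
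$M+1$ edges cross any gap between consecutive vertices.

\begin{lemma}
\label{lem:helix}
If $L\ge6M^6$, then $H(M,L)$ carries flux $M-1$.
\end{lemma}

\begin{proof}
Let $\Lambda=M^4$. Give the short edges orthonormal vectors. Take further
orthonormal vectors $\mathbf d_a$, indexed by integers and orthogonal to
these, and give the long edge $(i,i+M)$ the unit vector
\[
\Lambda^{-1/2}\sum_{a=i-\Lambda+1}^{i}\mathbf d_a .
\]
Every tree on $[L]$ has a node $S$ with $L/3\le|S|\le2L/3$, found by
descending from the root into the larger child. It suffices to bound the
flux of such a set.

If $S$ cuts at least $M^2$ short edges, then $\|\flux(S)\|\ge M$. Otherwise
$[L]$ splits into at most $M^2$ intervals, each contained in $S$ or in its
complement. Both $S$ and its complement then contain an interval of length
at least $L/(3M^2)\ge\Lambda+M$.

For $a\in[L-M+1]$, let $g(a)=|S\cap\{a,\ldots,a+M-1\}|$, and let $\chi$ be
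the indicator function of $S$. Whenever $a$ and $a+\Lambda$ are both in
$[L-M+1]$, the component of $\flux(S)$ along $\mathbf d_a$ is
\begin{equation}
\label{eq:comp}
\Lambda^{-1/2}\sum_{i=a}^{a+\Lambda-1}\bigl(\chi(i)-\chi(i+M)\bigr)
=\Lambda^{-1/2}\bigl(g(a)-g(a+\Lambda)\bigr).
\end{equation}
We have $0<g(a)<M$ only if the window $\{a,\ldots,a+M-1\}$ contains a short
edge that is cut. This happens for fewer than $M^3$ values of $a$. So in at
least $\Lambda-M^3$ residue classes modulo $\Lambda$, the function $g$
takes only the values $0$ and $M$.

Because of the two long intervals, $g$ takes both values in every class.
Each of these classes therefore has two consecutive members at which $g$
differs by $M$. By (\ref{eq:comp}),
\[
\|\flux(S)\|^2\ge(\Lambda-M^3)\,\frac{M^2}{\Lambda}=M^2-M\ge(M-1)^2 .
\qedhere
\]
\end{proof}

\section{Relating Multigraph Polynomials to SCFGs}
\label{sec:scfg}

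We now obtain multigraph polynomials as inside weights. The grammar will
depend only on a permutation, and the multigraph will be described entirely
by the input. Each boundary of a nonterminal will move through a list of
records, and its position will store the values of many edges at once. In
this way almost all of the $\log n$ bits of each boundary are used.

\subsection{Construction of the Grammar}

The terminals are $0,1,c,\#,\$$ and a skip symbol $\skp$. A \termdef{jump}
is a string
\[
u\,\#\,\skp^k\,\#\,u^\rev,\qquad u\in\{0,1\}^*,\ k\ge0 .
\]
Jumps are derived unambiguously by the context-free rules
$K\rightarrow0K0\mid1K1\mid\#K'$ and $K'\rightarrow\skp K'\mid\#$. Take two
copies $K_1,K_2$ of these rules, where $K_k$ writes its terminals in string
$k$ only. With the rule $J\rightarrow[K_1K_2,\,K_1K_2]$, the nonterminal
$J$ derives every pair of jumps exactly once. In the same way we obtain a
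nonterminal $F$ that derives every pair $[\skp^i,\skp^j]$ with $i,j\ge1$
exactly once.

Let $\pi$ be a permutation of $[r]$, $r\ge1$. In addition to the rules
above, the grammar $\gram_\pi$ has the start rule
\[
X\rightarrow[\,cA_1c\;cA_2c\cdots cA_rc,\;\;
cA_{\pi(1)}c\;cA_{\pi(2)}c\cdots cA_{\pi(r)}c\,],
\]
where all $A_i$ are occurrences of one nonterminal $A$. It also has the
following rules, whose two components are equal and are written once:
\[
A\rightarrow J\,c\,A',\qquad A'\rightarrow B\,c\,J,\qquad
B\rightarrow 0B0\mid 1B1\mid cAc\mid \$F\$ .
\]
All weights are one. In each of the two strings, $cAc$ derives a string of
the form
\begin{equation}
\label{eq:yield}
c\,j_1\,c\,a_1\;c\,j_2\,c\,a_2\cdots c\,j_\ell\,c\,a_\ell\;
\$\,\skp^i\,\$\;
a_\ell^\rev\,c\,j'_\ell\,c\cdots a_2^\rev\,c\,j'_2\,c\;
a_1^\rev\,c\,j'_1\,c .
\end{equation}
The jumps $j_1,j'_1,\ldots,j_\ell,j'_\ell$ and the number $i$ are chosen
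independently in the two strings. The binary words $a_1,\ldots,a_\ell$ are
the same in both.

For $r=1$ we call the grammar $\gram_2$, since it has two components. It is
binary. The same construction with one component, using $K$ in place of
$J$, gives a CFG $\gram_1$.

\subsection{Construction of the Input}

A \termdef{layout} of a multigraph $\Gamma$ on $\pi$ begins with a
partition of its vertices into nonempty \termdef{blocks}
$V_1,\ldots,V_r$, each linearly ordered. The blocks appear in the order
$1,\ldots,r$ in the first string and $\pi(1),\ldots,\pi(r)$ in the second.
Each block has four \termdef{tracks}, a left one and a right one in each
string. Two blocks that are consecutive in a string meet at a
\termdef{junction}, which adjoins the right track of the earlier block and
the left track of the later one. Junctions thus correspond to the edges of
$G_\pi$.

The layout assigns each edge of $\Gamma$ inside a block to one of the
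tracks of that block. It must assign every other edge to a junction between
the blocks of its two ends. Such an edge belongs to both adjoining tracks.

Consider a track of a block $v_1,\ldots,v_\ell$ and a time
$0\le i\le\ell$. An edge of this track is \termdef{open} at time $i$ in
either of two cases:
\begin{itemize}
\item it lies inside the block and has exactly one end in
$\{v_1,\ldots,v_i\}$;
\item it is assigned to a junction and has an end in
$\{v_{i+1},\ldots,v_\ell\}$.
\end{itemize}
The \termdef{load} of the layout is the largest number of edges open on one
track at one time.

\begin{lemma}
\label{lem:encode}
Let $\Gamma$ have maximum degree at most four and a layout on $\pi$ of load
at most $m$. Then $T_{\Gamma,b}$ is obtained from an inside polynomial of
$\gram_\pi$, for lengths $O(b^{m+4}\log b)$, by replacing each score with
$0$, $1$ or a variable. The same holds for $\gram_1$ and layouts with one
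block and two tracks.
\end{lemma}

\begin{proof}
We first turn each track into an automaton. Its \emph{states} at time $i$
are the assignments of values in $[b]$ to the edges open at that time. A
\emph{letter} at time $i\ge1$ is an assignment $a\in[b]^{E(v_i)}$. A
\emph{transition} at time $i$ is a triple $(q,a,q')$ of a state at time
$i-1$, a letter at time $i$ and a state at time $i$, any two of which agree
on their common edges. Since $q$ and $a$ determine $q'$, there are at most
$b^{m+4}$ transitions at each time.

The initial states of a track are the assignments to the edges of its
junction. A track that adjoins no junction has one initial state. Call a
choice of one complete run for each track \emph{consistent} if the tracks
of each block read the same letters, and the two tracks at each junction
start from the same assignment. The runs force the letters at the two ends
of every edge to agree on that edge. Conversely, an assignment to all edges
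determines all letters and states. Consistent choices therefore correspond
bijectively to the assignments $z\in[b]^E$.

Next we write the automata as text. We regard states of different tracks or
times as different, and letters of different vertices as different. Give
all states and letters distinct nonempty binary codes $\code{\cdot}$ of a
common length $O(\log b)$. The \emph{record} of a transition $(q,a,q')$ is
\[
\#\,\code{q}^\rev\,c\,\code{a}\,c\,\code{q'}\,\#,
\qquad\text{or}\qquad
\#\,\code{q}^\rev\,c\,\code{a}\,\$
\quad\text{at the last time of the block.}
\]
The text of a track lists its records in order of time. Each of the two
input texts is assembled as follows.
\begin{itemize}
\item A block contributes the text of its left track, one symbol $\skp$,
and the reversed text of its right track.
\item A junction contributes one record
$\#\,\code{q}^\rev\,c\,c\,\code{q'}\,\#$ for each assignment to its edges.
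Here $q$ and $q'$ are the corresponding initial states of the adjoining
right and left tracks.
\item The text begins with $c\,\code{q}\,\#$ and ends with
$\#\,\code{q'}^\rev c$, where $q$ and $q'$ are the initial states of the
first left track and the last right track.
\end{itemize}
Both texts have length $O(b^{m+4}\log b)$.

At each position, the symbol written there and the symbol $\skp$ get score
one, and all other symbols get score zero. There is one exception. In a
record of a left track of the first string, with letter $a$ for vertex $v$,
the first bit of $\code{a}$ gets score $y_{v,a}$. The score of $\skp$ at
that position remains one. Thus a derivation contributes only if its two
strings come from the texts by replacing some symbols with $\skp$.

Consider such a derivation. The factor $cc$ occurs only in the middle of
junction records. So each string (\ref{eq:yield}) starts at the beginning
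of the text or in the middle of a junction record. In both cases its first
$c$ is followed by $\code{q}\#$, where $q$ is an initial state of a left
track. The jump $j_1$ and the next symbol must then end with
$\#\code{q}^\rev c$. This factor occurs only at the start of records with
source state $q$, so $a_1$ is the code of the letter of one such record.

If that record is not at the last time, it continues with $c\code{q'}\#$,
and the argument repeats from $q'$. If it is at the last time, it continues
with $\$$. Hence the left half of (\ref{eq:yield}) selects a complete run
of a left track, with letter codes $a_1,\ldots,a_\ell$. The reversal of a
jump is a jump, so the right half likewise selects a run of a right track
with the same letters.

Codes of letters identify their vertices. The four runs selected by an
occurrence of $A$ therefore belong to the same block. Reading the first
string from left to right shows that the block of $A_i$ is $V_i$.
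Consecutive occurrences in either string share a junction record, so their
runs start from the same assignment. The derivation thus selects a
consistent choice.

Conversely, a consistent choice determines the selected records. All
positions between them are read as $\skp$, and the records occur in the
required order. This determines the strings derived by every occurrence of
$J$ and $F$, and gives exactly one derivation. Its score is
$\prod_v y_{v,z|_{E(v)}}$, where $z$ corresponds to the choice. Summing
over $z$ gives $T_{\Gamma,b}$. For $\gram_1$ we omit the second string.
\end{proof}

\begin{corollary}
\label{cor:transfer}
If the multigraph in Lemma~\ref{lem:encode} carries flux $\phi$, then the
grammar $\gram$ in that lemma satisfies $C_\gram(n)\ge n^{\phi/(m+4)-o(1)}$.
\end{corollary}

\begin{proof}
Given $n$, we can choose $b=n^{1/(m+4)-o(1)}$ so that the texts have length
at most $n$. The substitution in Lemma~\ref{lem:encode} does not increase
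the size of a circuit. Now apply Lemma~\ref{lem:flux}.
\end{proof}

\subsection{Binary Grammars}

We can now prove the lower bounds that match the size of the chart.

\begin{theorem}
\label{thm:binary}
The CFG $\gram_1$ and the binary SCFG $\gram_2$ satisfy
\[
C_{\gram_1}(n)\ge n^{2-o(1)}\qquad\text{and}\qquad
C_{\gram_2}(n)\ge n^{4-o(1)} .
\]
\end{theorem}

\begin{proof}
Let $D$ be the number of tracks, which is two for $\gram_1$ and four for
$\gram_2$. For an integer $k\ge1$, put $M=Dk$ and lay out $H(M,6M^6)$ as
one block in its natural order. Assign the long edge $(i,i+M)$ to a track
according to $i$ modulo $D$, and all short edges to the first track.

The long edges open at any one time have their tails among $M$ consecutive
vertices. The load is therefore at most $k+1$. By Lemma~\ref{lem:helix} and
Corollary~\ref{cor:transfer}, circuits need size at least
\[
n^{(Dk-1)/(k+5)-o(1)} .
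\]
The grammar does not depend on $k$, and the fraction tends to $D$ as $k$
grows.
\end{proof}

Valiant's algorithm computes the inside polynomial of any fixed CFG with
$n^{\omega+o(1)}$ operations \cite{Val75,BS07}. The first bound is thus
tight if $\omega=2$, and any increase in its exponent would prove that
$\omega>2$ over $\F_p$.

\subsection{Rules of Higher Rank}

We first give permutations for which a linear strategy is nearly optimal.
Let $W\ge2$ divide $r$. The \termdef{snake} permutation $\pi_{W,r}$ lists
the elements of $[r]$ congruent to $1$ modulo $W$ in increasing order, then
those congruent to $2$ in decreasing order, and so on, alternating the
direction. For example, $\pi_{3,9}$ is $1\,4\,7\,8\,5\,2\,3\,6\,9$.

\begin{theorem}
\label{thm:snake}
Let $W\ge2$, and let $r\ge6144\,W^{11}$ be a multiple of $W$. The linear
strategy that collects the nonterminals of $\pi_{W,r}$ in the order
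$1,\ldots,r$ has exponent at most $W+6$, and $e(\pi_{W,r})\ge W-1$.
\end{theorem}

\begin{proof}
Every edge of the permutation multigraph joins vertices at distance $1$ or
$W$, and all pairs at distance $W$ are joined. The step that adds
nonterminal $i$ involves its own four boundaries, at most $W-1$ edges that
pass over $i$, and at most three outer boundaries of earlier nonterminals.
This gives the first claim.

For the second, put $m=4W$ and $M=Wm$, and take $\Gamma=H(M,rm)$. The
hypothesis on $r$ says that $rm\ge6M^6$, so $\Gamma$ carries flux $M-1$.
Divide its vertices into $r$ consecutive blocks of size $m$.

A long edge joins blocks $i$ and $i+W$, and we assign it to their junction
in the second string. We assign a short edge between two blocks to their
junction in the first string, and a short edge inside a block to the left
track in the first string. The load is $m$. By
Corollary~\ref{cor:transfer},
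\[
e(\pi_{W,r})\ge\frac{4W^2-1}{4W+4}\ge W-1 . \qedhere
\]
\end{proof}

For arbitrary permutations, the two exponents are polynomially related.

\begin{theorem}
\label{thm:general}
Every permutation $\pi$ of rank at least three satisfies
\[
\tfrac17\sqrt{t(\pi)}\;\le\;e(\pi)\;\le\;\max\{6,t(\pi)\} .
\]
In particular, $e$ is bounded on a family of permutations if and only if
$t$ is bounded on it.
\end{theorem}

\begin{proof}
The upper bound is tabular parsing. For the lower bound, give the edges of
$G_\pi$ orthonormal vectors, so that $\|\flux(S)\|^2=\cut(S)$. By the
definition of $w(\pi)$, the multigraph $G_\pi$ carries flux
$\sqrt{w(\pi)}$. It has a layout on $\pi$ of load one, with one vertex in
each block and one edge at each junction. Corollary~\ref{cor:transfer} and
(\ref{eq:tw}) give
\[
e(\pi)\ge\tfrac15\sqrt{w(\pi)}\ge\tfrac15\sqrt{\tfrac23\,(t(\pi)-4)} .
\]
This is at least $\sqrt{t(\pi)}/7$ when $t(\pi)\ge784$. For smaller
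$t(\pi)$ we use $e(\pi)\ge4$, which follows from Theorem~\ref{thm:binary}.
\end{proof}

The upper bound in Theorem~\ref{thm:general} is not always tight. To see
this we use the following result of Gaspers \cite[Theorem~27]{Gas26}.
Consider a sum, over variables with finite domains, of a product of factors
that take values in a commutative ring. The \emph{width} of a factor is the
logarithm of the number of assignments to its variables. If the widths are
at most $\beta$ and add up to $\lambda$, then the sum can be evaluated with
\[
2^{O\left(\lambda/\sqrt{\log(2+\lambda/\beta)}\right)}
\]
operations, using the ring only through additions and multiplications.

\begin{theorem}
\label{thm:upper}
For every fixed SCFG whose rules have rank at most $r$, where $r\ge3$,
inside weights over any commutative ring can be computed with
$n^{O(r/\sqrt{\log r})}$ operations. Recognition can be done within the
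same time bound. Consequently, there are permutations of arbitrarily large
rank $r$ with $t(\pi)/e(\pi)=\Omega(\sqrt{\log r})$.
\end{theorem}

\begin{proof}
We compute the $O(n^4)$ chart entries in order of total span length. Rules
of rank at most two take $O(n^6)$ operations in all. Fix an entry and a
rule of rank $r'\ge3$. We use a variable for the end position of each
nonterminal in each string, except for the last nonterminal of that string.

Each nonterminal contributes one factor. This is its chart entry,
multiplied by the scores of the terminals that immediately precede it, and
of those that follow it in a string where it comes last. We set the factor
to zero unless its spans lie inside those of the entry and have smaller
total length. No derivation is lost, because every nonterminal derives at
least one terminal.

Each factor has at most four variables, and each variable occurs in two
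factors. We can therefore take $\beta=4\log(n+1)$ and
$\lambda=4(r'-1)\log(n+1)$, which gives the stated bound. For recognition
we give every rule weight one and count derivations. There are $2^{O(n)}$
of them, so arithmetic modulo an integer with $O(n)$ bits suffices.

Finally, there are permutations with $t(\pi)=\Omega(r)$ \cite{GS07}.
\end{proof}

\section{Discussion}
\label{sec:disc}

In this section we consider what these results say about the design of
parsers. It has long been known that SCFGs cannot always be binarized
\cite{AU72}. This fact left room for some other method that would compute
inside weights with one exponent for all SCFGs. Theorem~\ref{thm:general}
excludes every such method that can be expressed as an arithmetic circuit
over the integers or a finite prime field. On the snake permutations, even
the restriction to linear strategies costs only an additive constant in the
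exponent.

Our lower bounds concern the inside polynomial, in which each position
carries scores for several terminals. They do not give lower bounds for
Boolean circuits or random access machines that decide whether one given
string is grammatical. The restriction on the field enters only through
Theorem~\ref{thm:price}, so the proofs apply to any field over which that
statement holds.

\paragraph*{Open Problems}
We have not determined the worst-case parsing exponent for rank $r$. By
Theorems~\ref{thm:general} and~\ref{thm:upper}, it lies between
$\Omega(\sqrt r)$ and $O(r/\sqrt{\log r})$. We also do not know whether
some fixed CFG requires circuits of size $n^{\omega-o(1)}$, which would
show that Valiant's parser is optimal whatever the value of $\omega$.
Finally, it is natural to ask whether the hardness result of \cite{CGMRS}
extends from the exponent of the best linear strategy to the exponent
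$e(\pi)$ of the best circuit.

\end{document}
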